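# The Scaling Limit and the Critical Temperature of the Ising–Kac Model in Three Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Gibbs measure of the three-dimensional Ising model with a positive definite Kac interaction of range $1/\gamma$ converges to the $\Phi^4_3$ measure near the mean-field critical point. This holds on the torus for every mass, and in infinite volume throughout the high-temperature phase. For reflection positive interactions, including Kac's exponential one, we determine the critical temperature up to $o(\gamma^6)$. The last term of the expansion is given by the critical mass of $\Phi^4_3$. The proof rests on a robust formulation of the limiting measure and on a continuity method in the temperature.

**MSC 2020:** 82B20, 82B27, 81T08, 60H30.

## 1. Introduction

This paper concerns the Ising model with Gibbs weight
$$\exp\Big(\frac\beta2\sum_{x,y}J_\gamma(x-y)\sigma_x\sigma_y\Big),\qquad \sigma_x=\pm1, \tag{1}$$
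on $\mathbb Z^3$ or on a discrete torus. Here $J_\gamma$ is a probability distribution spread over distances of order $1/\gamma\gg1$. The main example is Kac's interaction
$$J_\gamma(x)\propto e^{-\gamma(|x_1|+|x_2|+|x_3|)}. \tag{2}$$

As $\gamma\downarrow0$, mean-field theory becomes exact and places the phase transition at $\beta=1$. It is expected to fail in a window of width $\gamma^6$. There the piecewise constant field defined by $X_\gamma(\gamma^4x)=\gamma^{-3}\sigma_x$ should converge to the $\Phi^4_3$ measure, with formal density
$$\exp\Big(-\int\tfrac12|\nabla\phi|^2+\tfrac1{12}\phi^4+\tfrac12(\mu-\infty)\phi^2\Big). \tag{3}$$
The infinite counterterm should appear as a displacement of the window that is much larger than its width; see [GLP, PRV].

Most rigorous results concern the Glauber dynamics. Its convergence to the dynamical $\Phi^4_d$ model was proved in [BPRS] for $d=1$, in [MW] for $d=2$ and in [GMW] for $d=3$. The Gibbs measure requires in addition a control of large fields, which Hairer and Iberti [HI] obtained on the two-dimensional torus. For the critical temperature, Bricmont and Fontaine [BF] found the first correction for a particular Kac interaction in $d\ge3$, and Cassandro, Marra and Presutti [CMP] proved a one-sided bound in $d=2$. To our knowledge, in three dimensions neither the convergence of the Gibbs measure nor the position of the critical point within the window was known.

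To locate the window, set
$$g_\gamma:=\sum_{m\ge1}(1-\gamma^6)^mJ_\gamma^{*m},\qquad z_\gamma:=1+g_\gamma(0)-\frac23\sum_xg_\gamma(x)^3. \tag{4}$$
On a torus, $J_\gamma$ is periodised in both (1) and (4). Let $\mu_c$ be the mass at which the infinite-volume susceptibility of $\Phi^4_3$ diverges, with the standard counterterm recalled in Section 2.1. Let $\beta_c(\gamma)$ be the critical point of (1) on $\mathbb Z^3$.

**Theorem.** *Let $J_\gamma$ satisfy Assumption 1 below, and let $\beta=z_\gamma-\mu\gamma^6+o(\gamma^6)$.*

1. *On the torus of side $L\gamma^{-4}$, with $L\ge1$ fixed, $X_\gamma$ converges in law to the $\Phi^4_3$ measure of mass $\mu$, for every $\mu\in\mathbb R$.*
2. *On $\mathbb Z^3$, if $\mu>\mu_c$, then $\beta<\beta_c(\gamma)$ for small $\gamma$, and $X_\gamma$ converges in law to the $\Phi^4_3$ measure of mass $\mu$ on $\mathbb R^3$.*
3. *If $J_\gamma$ is also reflection positive, as (2) is, then*
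$$\beta_c(\gamma)=1+g_\gamma(0)-\frac23\sum_xg_\gamma(x)^3-\mu_c\gamma^6+o(\gamma^6).$$

Assumption 1 requires $J_\gamma$ to be positive definite. Without reflection positivity, we obtain only the lower bound on $\beta_c(\gamma)$ contained in item 2.

Our argument for Gibbs measures resembles, and borrows terminology from, the strategy by which Broux, Otto and Steele [BOS] solve the $\Phi^4$ equation. They recast the equation in a *robust formulation*, which couples a linear equation to an algebraic constraint and survives the removal of the regularisation. They estimate solutions, their differences and the linearisation under a weak a priori hypothesis, and then run a continuity method.

For us the unknown is a random field. Its robust formulation prescribes, up to a small error, the conditional expectation of the field given a noisy observation. The linearisation of this conditional expectation is the two-point function. A weak bound on the two-point function suffices for the a priori estimate, which returns a better one. The continuity parameter is the temperature.

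Several further ingredients come from elsewhere. Bootstrapping the two-point function goes back to Brydges, Fröhlich and Sokal [BFS], who use skeleton inequalities. The observation process is stochastic localisation [El, EM], a form of Polchinski's flow [Po]. The backward equation for the remainder of a truncated flow is taken from [DFG, GM]; see also [DGR]. Using the Ding–Song–Sun inequality [DSS] along the flow is an idea of Bauerschmidt and Dagallier [BD1, BD2].

### Article Structure

Section 2 introduces the models and the robust formulation. It states Theorem 1 and the three results from which it follows. Section 3 explains the strategy and states the main lemmas. Section 4 proves the a priori estimate, and Section 5 proves existence and uniqueness. Section 6 deduces the theorem above. The deterministic estimates are in Appendix A.

## 2. Assumptions and Main Results

### 2.1. On the Models

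**Assumption 1.** The distribution $J_\gamma$ is invariant under the lattice symmetries fixing the origin. For constants $c,C>0$ and all $k\in[-\pi,\pi]^3$,
$$0\le\hat J_\gamma(k)\le\frac1{1+c|k|^2/\gamma^2},\qquad J_\gamma(0)\le C\gamma^3,$$
$$\gamma^2\sum_x|x|^2J_\gamma(x)\to6,\qquad \gamma^4\sum_x|x|^4J_\gamma(x)\le C.$$

This holds for (2), whose Fourier transform is $\prod_i\big(1+\frac{1-\cos k_i}{\cosh\gamma-1}\big)^{-1}$. It also holds for the convolution square of the uniform distribution on a cube of suitable side.

**Setting and notations.** Let $\Lambda=\varepsilon\mathbb Z^3/L\mathbb Z^3$, with $L\ge1$ and $\varepsilon$ small. Integrals, scalar products and the norms $\|\cdot\|_q$ refer to the measure $\varepsilon^3\sum_x$. We use one letter for a convolution operator, its kernel on $\varepsilon\mathbb Z^3$ and the periodisation of that kernel. For a random field, we write
$$[X]_q:=\sup_x(\mathbb E|X(x)|^q)^{1/q}.$$
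Implicit constants do not depend on $\varepsilon$ or $L$, nor on the scale parameters $\tau,s,u$.

A *model* is one of the following two families of measures:
$$\nu_{\tau,h}(d\phi)\propto e^{-\frac12(\phi,(A+\tau J)\phi)+(h,\phi)}\prod_{x\in\Lambda}\varrho(d\phi_x),\qquad\tau\le\Theta,\quad h\in\mathbb R^\Lambda. \tag{5}$$

- **Kac model.** Here $\varepsilon=\gamma^4$ and $\Theta=\gamma^{-6}$. The operator $J$ is convolution with $J_\gamma$, and $A=\Theta(1-J)$. The measure $\varrho$ is uniform on $\pm\sqrt{z\Theta}$, where $z$ is (4) on the torus. Thus $\nu_{\tau,0}$ is the law of $\sqrt zX_\gamma$ at $\beta=z(1-\tau\gamma^6)$.
- **Lattice $\Phi^4$ model.** Here $\Theta=\infty$, $J=1$ and $A=-\Delta_\varepsilon$ is the nearest-neighbour Laplacian. Further, $\varrho(d\phi)=\exp(-\varepsilon^3(\frac1{12}\phi^4+\frac r2\phi^2))\,d\phi$, with $r=-C_1(0)+\frac23\int_\Lambda C_1^3$ and $C_1=(1-\Delta_\varepsilon)^{-1}$. This is the regularisation of (3) used in [BD1].

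Write $a_\tau(h)$ for the mean of $\nu_{\tau,h}$ and $S_\tau$ for the two-point function of $\nu_{\tau,0}$. The susceptibility and the bubble are
$$\chi_\tau:=\hat S_\tau(0),\qquad \mathcal B_\tau:=(S_\tau JS_\tau)(0).$$

In both models the field is *associated*: increasing functions of it are nonnegatively correlated (FKG). Moreover,
$$0\le\operatorname{Cov}_{\nu_{\tau,h}}(\phi_x,\phi_y)\le S_\tau(x-y)\quad\text{for all }h, \tag{6}$$
$$0\le-\partial_\tau S_\tau\le S_\tau JS_\tau\quad\text{pointwise}. \tag{7}$$
The upper bound in (6) is [DSS, Corollary 1.3]; see [BD1, Section 2] for the $\Phi^4$ case. The bounds (7) are the Griffiths and Lebowitz inequalities.

For $L\in[1,\infty]$, let $\mathbb T_L=\mathbb R^3/L\mathbb Z^3$, with $\mathbb T_\infty=\mathbb R^3$, and let $\mathcal X=L^1\cap L^2(\mathbb T_L)$. An *approximating sequence* for $\mathbb T_L$ is a sequence of models with $\varepsilon_j\to0$. Its side lengths equal $L$ if $L<\infty$, and tend to infinity otherwise. We regard lattice fields as functions that are constant on cells. If $L=\infty$, we extend them by zero outside the centred fundamental domain. The operator $P$ takes cell averages on that domain.

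### 2.2. Expansion and Robust Formulation

For $0<\tau\le\Theta$, put
$$C_\tau:=(A+\tau J)^{-1},\qquad K_\tau:=-\partial_\tau C_\tau=C_\tau JC_\tau,\qquad G_\tau:=\int_\tau^\Theta K_s\,ds.$$

A *kernel of degree $n$* is a finite signed measure $M$ on $(\mathbb R^3)^n$. It acts on fields by $M(\varphi)(x)=\int M(dy)\prod_i\varphi(x+y_i)$. We use the norms
$$\|M\|_{(\tau)}:=\int w_\tau\,d|M|,\qquad w_\tau(y):=\big(1+\sqrt\tau\max_i|y_i|\big)^{1/4}.$$
They increase with $\tau$ and are submultiplicative under composition.

**Lemma 1 (Gaussian Kernels).** *The kernel $C_\tau$ is nonnegative with mass $1/\tau$. On the torus,*
$$0\le K_\tau\le K_\tau(0)\lesssim\tau^{-1/2}+L^{-3}\tau^{-2}. \tag{8}$$
*On $\varepsilon\mathbb Z^3$, for $1\le\tau\le s\le\Theta$, we have $\|J\|_{(\tau)}+\tau\|C_\tau\|_{(\tau)}\lesssim1$ and*
$$\|C_\tau(\cdot+y)-C_\tau\|_{(\tau)}\lesssim\tau^{-1}(\tau/s)^{1/8}w_s(y). \tag{9}$$
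*Let $\mathsf C_\tau:=(\tau-\Delta)^{-1}$. Along an approximating sequence, $C_\tau\to\mathsf C_\tau$ weakly as kernels on $\mathbb R^3$. For the periodised kernels, $K_\tau\to\mathsf C_\tau*\mathsf C_\tau$ locally uniformly, $JC_\tau\to\mathsf C_\tau$ in $\mathcal X$, and $J^{1/2}C_\tau\to\mathsf C_\tau$ in $L^2$.*

Define the effective force $F_\tau$ by
$$a_\tau(h)=\varphi-C_\tau F_\tau(\varphi),\qquad\varphi=C_\tau h.$$
In the lattice $\Phi^4$ model we set $F_\infty(\varphi)=\frac13\varphi^3+r\varphi$. In the Kac model, $\nu_{\Theta,h}$ is a product measure and $\varepsilon^3=\Theta^{-2}$. Hence
$$F_\Theta(\varphi)=\Theta\varphi-\Theta\sqrt{z\Theta}\tanh\big(\sqrt{z/\Theta}\,\varphi\big)=\Theta(1-z)\varphi+\frac{z^2}3\varphi^3-\frac{2z^3}{15\Theta}\varphi^5+\cdots. \tag{10}$$

Let $\lambda$ be the cubic coefficient of $F_\Theta$. We sort the Taylor series into orders:

- $F^1_\Theta:=\lambda\varphi^3-3\lambda G_1(0)\varphi$, with $G_1$ periodised;
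- $F^2_\Theta$ consists of the quintic term and the remaining linear term;
- $F^k_\Theta$, for $k\ge3$, is the term of degree $2k+1$.

For $\tau<\Theta$, define odd polynomials $F^k_\tau$ of degree at most $2k+1$ by
$$\partial_\tau F^k=-\tfrac12\Delta_{K_\tau}F^k+\sum_{i+l=k}(F^i)'\,K_\tau F^l. \tag{11}$$
Here the prime is the derivative in $\varphi$, and $\Delta_{K_\tau}$ contracts the second derivative with the periodised $K_\tau$. In the sum we use the kernel $K_\tau$ on $\varepsilon\mathbb Z^3$, which has the same action on periodic fields. Thus (11) defines symmetric kernels $F^{k,n}_\tau$ of degree $n$, by induction upwards in $k$ and downwards in $n$. If $\Theta=\infty$, the integrals converge because $K_s=O(s^{-2})$ at fixed $\varepsilon$.

We fix $N:=12$ and $\kappa:=9/20$, and set
$$\mathsf F_\tau:=\sum_{k\le N}F^k_\tau,\qquad \Pi_\tau(h):=\varphi-C_\tau\mathsf F_\tau(\varphi).$$

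**Lemma 2 (Bounds on the Expansion).** *For $1\le\tau\le\Theta$ and $k\le N$,*
$$\|C_\tau F^{k,n}_\tau\|_{(\tau)}+\|F^{k,n}_\tau C_\tau\|_{(\tau)}\lesssim\tau^{-k\kappa-(n-1)/4}, \tag{12}$$
*where $C_\tau$ acts on the output in the first term and on one argument in the second. Along an approximating sequence for $\mathbb T_L$, the kernel $C_\tau F^{k,n}_\tau$ converges weakly to a kernel $W^{k,n}_\tau$. The limit depends on $L$, but not on the sequence or the type of model.*

The limits define a continuum expansion
$$\bar\Pi_\tau(h):=\varphi-\sum_{k,n}W^{k,n}_\tau(\varphi),\qquad\varphi(x):=h(\mathsf C_\tau(x-\cdot)).$$

**Definition 1.** A random distribution $\phi$ on $\mathbb T_L$ satisfies the *robust formulation* with mass $\mu$ if the following hold.

1. It is stationary and even in law, and the family $(\phi(f))_{f\ge0}$ is associated. For some $M$, all $\tau\ge1$ and all test functions $f$,
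$$\log\mathbb Ee^{\phi(f)}\le M\big(\tau^{1/2}\|f\|_1^2+\tau^{-1}\|f\|_2^2\big). \tag{13}$$
2. Let $\xi$ be an independent white noise, and put $h_\tau=(\tau-\mu)\phi+\sqrt{\tau-\mu}\,\xi$. There is $e(\tau)=o(1/\tau)$ such that, for large $\tau$ and all $f$,
$$\big\|\mathbb E[\phi(f)\mid h_\tau]-(\bar\Pi_\tau(h_\tau),f)\big\|_{L^2(\Omega)}\le e(\tau)\|f\|_1. \tag{14}$$

By (13), $\phi(f)$ extends continuously to $f\in\mathcal X$. In particular $\varphi$ is a stationary field that is continuous in every $L^q(\Omega)$, so $\bar\Pi_\tau(h_\tau)$ is well defined.

### 2.3. Main Results

**Theorem 1 (Main Theorem).** *Let $L\in[1,\infty]$. There are a nonincreasing function $\bar\chi_L:\mathbb R\to(0,\infty]$ and laws $\Phi_{L,\mu}$, defined whenever $\bar\chi_L(\mu)<\infty$, with the following property. Along every approximating sequence, and for all $\mu_j\to\mu$, we have $\chi_{\mu_j}\to\bar\chi_L(\mu)$. If this limit is finite, then $\nu_{\mu_j,0}\to\Phi_{L,\mu}$ weakly on the space of distributions.*

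Since lattice $\Phi^4$ sequences are included, $\Phi_{L,\mu}$ is the $\Phi^4_3$ measure. We set
$$\mu_c:=\inf\{\mu:\bar\chi_\infty(\mu)<\infty\}.$$

Theorem 1 follows from three results. Call a random lattice field $h$ *$(\tau,M)$-admissible* if
$$[C_\tau h]_q+[a_\tau(h)]_q\le M\sqrt q\,\tau^{1/4}\quad\text{for all }q\ge2.$$

**Theorem 2 (A Priori Estimates).** *There are constants $c_0$ and $\tau_0\ge1$ such that, in every model and for $\tau_0\le\tau\le\Theta$,*
$$|\hat S_\tau(p)/\hat C_\tau(p)-1|\le c_0\tau^{-\kappa}\le\tfrac12\quad\text{for all }p, \tag{15}$$
$$[a_\tau(h)-\Pi_\tau(h)]_2\lesssim_M\tau^{-4}\quad\text{for all $(\tau,M)$-admissible }h. \tag{16}$$

**Theorem 3 (Existence).** *Suppose that $\mu_j\to\mu$ and that $\chi_{\mu_j}$ is bounded along an approximating sequence. Then a subsequence of $\nu_{\mu_j,0}$ converges to the law of a solution $\phi$ of the robust formulation with mass $\mu$. Along this subsequence, $\chi_{\mu_j}\to\sup_f\mathbb E\phi(f)^2/\|f\|_2^2$.*

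**Theorem 4 (Uniqueness).** *Let $\phi$ solve the robust formulation with mass $\mu$. Along every approximating sequence of lattice $\Phi^4$ models with $\chi_\mu$ bounded, $\nu_{\mu,0}$ converges to the law of $\phi$.*

## 3. Proof Strategies

### 3.1. A Priori Estimates: Strategy of Proof

**A linear equation for the remainder.** Given $h_\tau$, sample $\phi$ from $\nu_{\tau,h_\tau}$ and observe
$$h_s=h_\tau+(s-\tau)J\phi+J^{1/2}Z_{s-\tau},\qquad s\ge\tau,$$
where $Z$ is an independent standard Brownian motion on $L^2(\Lambda)$. By Bayes' formula, the law of $\phi$ given the past $\mathcal F_s$ of $h$ is $\nu_{s,h_s}$. So $a_s:=a_s(h_s)$ is a martingale. In terms of the innovation Brownian motion $B$,
$$dh_s=Ja_s\,ds+J^{1/2}dB_s,\qquad da_s=\operatorname{Cov}(\nu_{s,h_s})J^{1/2}dB_s. \tag{17}$$
By (6) the drift is Lipschitz, so we may solve (17) for any prescribed $B$.

With $\varphi_s=C_sh_s$, the process $F_s(\varphi_s)=h_s-(A+sJ)a_s$ is a martingale, and
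$$d\varphi_s=-K_sF_s(\varphi_s)\,ds+C_sJ^{1/2}dB_s.$$
By Itô's formula and (11), the remainder $Y_s:=F_s(\varphi_s)-\mathsf F_s(\varphi_s)$ therefore solves
$$Y_s=\mathbb E\Big[Y_\Theta-\int_s^\Theta\big(U_u+\mathsf F_u'(\varphi_u)K_uY_u\big)\,du\,\Big|\,\mathcal F_s\Big], \tag{18}$$
with
$$U_u=H_u(\varphi_u),\qquad H_u:=\sum_{\substack{i,l\le N\\ i+l>N}}(F^i_u)'K_uF^l_u.$$

If $\Theta=\infty$, we read $Y_\Theta=0$. Indeed, integration by parts gives $F_s(\varphi_s)=\mathbb E[F_\infty(\phi)|\mathcal F_s]$. At fixed $\varepsilon$ and $L$, we have $\varphi_s\to\phi$ in every $L^q(\Omega)$ and $\mathsf F_s\to F_\infty$ coefficientwise. Hence $Y_s\to0$ in every $L^q(\Omega)$.

**The weak hypothesis.** We estimate (18) for $\tau\ge1$ under the assumption
$$\hat S_s(p)\le2\hat C_s(p)\quad\text{for all }p\text{ and all }s\in[\tau,\Theta]. \tag{$H_\tau$}$$

**Lemma 3 (Propagation of Moments).** *Assume $(H_\tau)$, and let $h_\tau$ be $(\tau,M)$-admissible. Then $[\varphi_s]_q+[a_s]_q\lesssim_M\sqrt q\,s^{1/4}$ for all $s\in[\tau,\Theta]$ and $q\ge2$.*

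**Lemma 4 (Linear Estimate).** *In the setting of Lemma 3, fix $q,b\ge2$ and let $\eta>0$. Let $Y$ be any solution of (18) with $\sup_s[Y_s]_q<\infty$, for a source $U$ and a terminal value $Y_\Theta$. Suppose that*
$$[U_u]_q\le\eta u^{-b},\qquad[Y_\Theta]_q\le\eta\Theta^{1-b},\qquad[C_uY_u]_{2q}\le\eta u.$$
*Then $[Y_s]_q\lesssim_{M,q,b}\eta s^{1-b}$.*

We apply Lemma 4 twice: to the remainder, and to the difference of two remainders. The second application controls the derivative of $a_\tau$ at $h=0$, which is $S_\tau$. This improves $(H_\tau)$.

### 3.2. Existence and Uniqueness: Strategy of Proof

Existence amounts to passing to the limit in (16). For uniqueness, we note that (14) determines the logarithmic gradient of the law of $h_\tau$ up to a small error. A logarithmic Sobolev inequality then determines the law itself. Both arguments need two further lemmas.

**Lemma 5 (Bounded Susceptibility).** *Suppose that $|\mu|,\chi_\mu\le R$ and that $\varepsilon$ is small depending on $R$. Then there is $M=M(R)$ such that $\nu_{\mu,0}$ satisfies (13) for $1\le\tau\le\Theta$, and*
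$$0\le\chi_\mu-\hat S_\mu(p)\le M|p|^2. \tag{19}$$

**Lemma 6 (Admissibility).** *Let $\tau_0\le\tau\le\Theta$ and $0<t\le2\tau$. Let $\psi$ be an even, associated lattice field satisfying (13) for this $\tau$. Let $\xi$ be an independent lattice white noise. Then $h=tJ\psi+\sqrt t\,J^{1/2}\xi$ is $(\tau,M')$-admissible, with $M'$ depending only on $M$.*

## 4. A Priori Estimates and the Continuity Method

### 4.1. Proof of Lemma 3

By $(H_\tau)$ and (8), we have $\chi_s\le2/s$ and $\mathcal B_s\le4K_s(0)\lesssim s^{-1/2}$. By (6), (17) and the nonnegativity of $J$, the quadratic variation of $a_s(x)$ is at most $\int_\tau^s\mathcal B_u\,du\lesssim s^{1/2}$. This gives the bound on $a_s$.

Next, the resolvent identity gives
$$\varphi_s=\big(1-(s-\tau)JC_s\big)C_\tau h_\tau+C_sJ\int_\tau^sa_u\,du+C_sJ^{1/2}(B_s-B_\tau).$$
The first two terms are controlled because $JC_s$ is nonnegative with mass $1/s$. The third is Gaussian with variance $(s-\tau)K_s(0)\lesssim s^{1/2}$. ∎

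### 4.2. Proof of Lemma 4

Set $V_u=C_uY_u$, so that $\mathsf F_u'K_uY_u=(\mathsf F_u'C_uJ)V_u$. Choose
$$q_1=2q(1+\log u),\qquad \frac1{q_1}+\frac1{q_2}=\frac1q.$$
The polynomial $\mathsf F_u'$ has degree at most $2N$. Hence (12), Lemma 3 and Hölder's inequality give
$$[\mathsf F_u'(\varphi_u)K_uY_u]_q\lesssim u^{-\kappa}(1+\log u)^N[V_u]_{q_2}.$$

Let $v=[V_u]_q+\eta u^{-b}$, so that $[V_u]_{2q}\le u^{b+1}v$. Interpolation with exponent $\theta=2q/q_1=1/(1+\log u)$ yields
$$[V_u]_{q_2}\le[V_u]_q^{1-\theta}[V_u]_{2q}^{\theta}\le u^{(b+1)\theta}v\le e^{b+1}v.$$
Since $[V_u]_q\le u^{-1}[Y_u]_q$, equation (18) implies
$$[Y_s]_q\lesssim\eta s^{1-b}+\int_s^\Theta u^{-1-\kappa}(1+\log u)^N[Y_u]_q\,du.$$
The weight is integrable on $[1,\infty)$, and Gronwall's lemma concludes the proof. ∎

### 4.3. Proof of Theorem 2

In Steps 1–3 we fix $\tau\ge1$ and assume $(H_\tau)$.

**Step 1. The remainder.** Let $h_\tau$ be admissible. By (12), the degree-$n$ kernel of $H_u$ has norm $\lesssim u^{-(N+1)\kappa-(n-1)/4}$. As $(N+1)\kappa>5$, Lemma 3 gives $[H_u(\varphi_u)]_q\lesssim u^{-4}$ for each fixed $q$.

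In the Kac model, $Y_\Theta$ is the Taylor remainder of (10). All derivatives of $\tanh$ are bounded, so this remainder and its derivative satisfy, for all $\varphi$,
$$|Y_\Theta|\lesssim\Theta^{-N}|\varphi|^{2N+3},\qquad|Y_\Theta'|\lesssim\Theta^{-N}|\varphi|^{2N+2}. \tag{20}$$
Thus $[Y_\Theta]_q\lesssim\Theta^{-5}$.

Finally, $C_uY_u=\Pi_u(h_u)-a_u$, so $[C_uY_u]_{2q}\lesssim u^{1/4}$ by (12) and Lemma 3. Lemma 4 with $b=4$ gives
$$[Y_s]_q\lesssim s^{-3},\qquad[C_sY_s]_q\lesssim s^{-4}. \tag{21}$$
At $s=\tau$, this is (16).

**Step 2. Differences.** Take deterministic initial values $h_\tau$ and $\tilde h_\tau=0$, with $\eta:=\|h_\tau\|_\infty\le1$. Both are $(\tau,3)$-admissible by (6) and $(H_\tau)$. Solve (17) from both with the same $B$.

By (6), the map $a_u$ is Lipschitz in the supremum norm with constant $\chi_u\le2/u$. Hence, almost surely,
$$\|h_u-\tilde h_u\|_\infty\le\eta u^2,\qquad\|\varphi_u-\tilde\varphi_u\|_\infty+\|a_u-\tilde a_u\|_\infty\le3\eta u.$$
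The difference $Y-\tilde Y$ solves (18) with source
$$U_u=H_u(\varphi_u)-H_u(\tilde\varphi_u)+\big(\mathsf F_u'(\varphi_u)-\mathsf F_u'(\tilde\varphi_u)\big)K_u\tilde Y_u.$$
Telescope the products of fields, and use (12), Lemma 3 and (21) with $q=4$. This gives
$$[U_u]_2\lesssim\eta u^{-3},\qquad[C_u(Y_u-\tilde Y_u)]_4\lesssim\eta u.$$
By (20), we also have $[Y_\Theta-\tilde Y_\Theta]_2\lesssim\eta\Theta^{-4}$. Lemma 4 with $b=3$ now yields
$$\|Y_\tau-\tilde Y_\tau\|_\infty\lesssim\tau^{-2}\|h_\tau\|_\infty. \tag{22}$$

**Step 3. Linearisation.** Differentiate the identity
$$h-C_\tau^{-1}a_\tau(h)=\mathsf F_\tau(C_\tau h)+Y_\tau$$
at $h=0$. By (12) and (22), the operator $1-C_\tau^{-1}S_\tau$ has norm at most $c_0\tau^{-\kappa}$ on $L^\infty(\Lambda)$. Here $c_0$ does not depend on the model or on $\tau$. Applying this operator to $\cos(p\cdot x)$ gives the first inequality in (15).

**Step 4. Continuity method.** Choose $\tau_0\ge1$ with $c_0\tau_0^{-\kappa}\le\frac12$, and let
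$$\mathcal T:=\{\tau\in[\tau_0,\Theta]:(H_\tau)\text{ holds}\}.$$
This set is not empty. In the Kac model, $\hat S_\Theta/\hat C_\Theta=z\le2$ by (26) below. In the $\Phi^4$ model, $\hat S_s/\hat C_s\to1$ as $s\to\infty$ on a fixed lattice.

The set $\mathcal T$ is closed, because $S_s$ is continuous in $s$. It is relatively open, because Step 3 improves the constant $2$ to $3/2$ and there are only finitely many $p$. Hence $\mathcal T=[\tau_0,\Theta]$, and Steps 1 and 3 prove the theorem. ∎

## 5. Existence and Uniqueness for the Robust Formulation

### 5.1. Proof of Lemma 5

By (15) and the monotonicity of $\chi$, for $\mu\le s\le\Theta$,
$$\chi_s\lesssim(1\vee s)^{-1},\qquad\exp\int_\mu^s\chi_u\,du\lesssim1\vee s. \tag{23}$$
By (7), we have $-\partial_s\mathcal B_s\le2\chi_s\mathcal B_s$. So the bound $\mathcal B_s\lesssim(1\vee s)^{-1/2}$ extends from $s\ge\tau_0$ down to $s=\mu$.

Taylor's formula and (6) bound the left-hand side of (13) by $\frac12(|f|,S_\mu|f|)$. Integrating (7), we obtain for $\tau\ge\tau_0\vee R$
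$$(|f|,S_\mu|f|)\le\chi_\tau\|f\|_2^2+\|f\|_1^2\int_\mu^\tau\mathcal B_s\,ds.$$
This proves (13) for such $\tau$. Smaller $\tau\ge1$ only change the constant.

For (19), put $v_s=\chi_s-\hat S_s(p)=\int(1-\cos p\cdot x)S_s(x)\,dx\ge0$. By (7),
$$-\partial_sv_s\le\chi_s^2-\hat J(p)\hat S_s(p)^2\le2\chi_sv_s+\chi_s^2(1-\hat J(p)).$$
In the Kac model $v_\Theta=0$, so (23) and Gronwall's lemma give $v_\mu\lesssim\Theta(1-\hat J(p))\lesssim|p|^2$.

In the $\Phi^4$ model $\hat J=1$. On a fixed lattice, Laplace's method gives $s^2S_s(x)\to-A(x)$ for $x\ne0$. Hence $v_\mu\lesssim\lim_{s\to\infty}s^2v_s=\hat A(p)\le|p|^2$. ∎

### 5.2. Proof of Lemma 6

A Gaussian vector with nonnegative covariances is associated [Pi]. Increasing functions and independent sums preserve association, so $h$ is associated.

Let $\Psi(h)$ be $a_\tau(h)(x)$ or $C_\tau h(x)$. Correspondingly, let $f$ be $S_\tau(x-\cdot)$ or $C_\tau(x-\cdot)$. By (6), both $\Psi(h)$ and $(f,h)-\Psi(h)$ are odd and increasing. For $\theta>0$, association and Jensen's inequality give
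$$\mathbb Ee^{\theta(f,h)}\ge\mathbb Ee^{\theta\Psi}\,\mathbb Ee^{\theta((f,h)-\Psi)}\ge\mathbb Ee^{\theta\Psi}.$$
By (8) and (15), we have $\|Jf\|_1\le2/\tau$ and $\|Jf\|_2^2\le(f,Jf)\lesssim\tau^{-1/2}$. So (13) gives $\log\mathbb Ee^{\theta(f,h)}\lesssim\theta^2\tau^{1/2}$. Since $\Psi$ is symmetric in law, the moment bounds follow. ∎

### 5.3. Proof of Existence

We use the following observation here and in Section 5.4.

$(*)$ Let $M_j\to M$ weakly, with $\sup_j\|M_j\|_{(\tau)}<\infty$. Let $v_j$ be uniformly bounded maps into a Banach space. Suppose that $v$ is continuous and that $v_j(y_j)\to v(y)$ whenever $y_j\to y$. Then $\int v_j\,dM_j\to\int v\,dM$.

Indeed, the weight reduces the claim to a compact set. There $v_j\to v$ uniformly, and $v$ is a uniform limit of continuous maps with finite-dimensional range.

**Step 1. Compactness.** Let $\phi_j$ have law $\nu_{\mu_j,0}$. By Lemma 5, the maps $f\mapsto\phi_j(f)$ are uniformly bounded from $\mathcal X$ to each $L^q(\Omega)$. Along a subsequence, $\phi_j$ thus converges in law to some $\phi$, jointly on finitely many $f\in\mathcal X$ and with all moments. Evenness, association and (13) pass to the limit. Stationarity follows by approximating translations with lattice translations.

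**Step 2. The conditional expectation.** Fix $\tau>\tau_0\vee|\mu|$. Set $t_j=\tau-\mu_j$ and $h_j=t_jJ\phi_j+\sqrt{t_j}J^{1/2}\xi$. Then $\mathbb E[\phi_j|h_j]=a_\tau(h_j)$. By Lemmas 5 and 6, the field $h_j$ is admissible with a constant independent of $j$ and $\tau$.

Let $f$ be a test function, and let $\Psi$ be a bounded continuous function of finitely many tests of $h_j$. Then (16) gives
$$\big|\mathbb E\big[(\phi_j-\Pi_\tau(h_j),f)\,\Psi(h_j)\big]\big|\lesssim\tau^{-4}\|f\|_1\|\Psi(h_j)\|_{L^2(\Omega)}.$$
By Lemma 1, the fields $\phi_j$ and $h_j$ and the values $C_\tau h_j(x_j)$, for $x_j\to x$, converge jointly in law with all moments. Their limits are $\phi$, $h_\tau$ and $\varphi(x)$. Lemma 2 and $(*)$ therefore allow us to pass to the limit in the last display. The functions $\Psi(h_\tau)$ are dense in $L^2(\sigma(h_\tau))$, so (14) holds with $e(\tau)\lesssim\tau^{-4}$.

**Step 3. The susceptibility.** By (19), for smooth compactly supported $f$,
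$$0\le\chi_{\mu_j}\|Pf\|_2^2-\mathbb E\phi_j(f)^2\lesssim\|\nabla f\|_2^2.$$
Let $j\to\infty$. The ratio $\|\nabla f\|_2/\|f\|_2$ can be made arbitrarily small, which proves the last assertion of Theorem 3. ∎

### 5.4. Proof of Uniqueness

Fix a large $\tau$, and put $t=\tau-\mu$ and $h=t\phi+\sqrt t\,\xi$. In this proof, $a_\tau$ and $\Pi_\tau$ belong to the $j$-th lattice $\Phi^4$ model, and $\phi_j$ has law $\nu_{\mu,0}$.

**Step 1. Comparison of conditional expectations.** We claim that
$$\limsup_{j\to\infty}\frac1{|\Lambda|}\int_\Lambda\mathbb E\big|\mathbb E[P\phi(x)\mid Ph]-a_\tau(Ph)(x)\big|^2dx\lesssim(e(\tau)+\tau^{-4})^2, \tag{24}$$
where $|\Lambda|$ is the volume. By Jensen's inequality, we may condition on $h$ instead of $Ph$.

Apply (14) to the normalised indicator of a cell. This replaces $\mathbb E[P\phi(x)|h]$ by $P\bar\Pi_\tau(h)(x)$, with error $e(\tau)$. By Lemma 6, the field $Ph$ is admissible. So (16) replaces $a_\tau(Ph)$ by $\Pi_\tau(Ph)$, with error $O(\tau^{-4})$.

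It remains to compare $\Pi_\tau(Ph)(x)$ with $P\bar\Pi_\tau(h)(x)$. Both are bounded in $L^2(\Omega)$, uniformly in $j$ and $x$. If $L=\infty$, we may thus discard a boundary layer whose width tends to infinity and whose relative volume tends to zero.

Let $x_j$ be any sequence of remaining points. We have $C_\tau Ph(x_j+y)=h(f_{j,y})$, where $f_{j,y}$ is the periodised kernel centred at $x_j+y$ and restricted to the fundamental domain. By Lemma 1, $f_{j,y_j}(x_j+\cdot)\to\mathsf C_\tau(y-\cdot)$ in $\mathcal X$ whenever $y_j\to y$. Stationarity, (13), Lemma 2 and $(*)$ with values in $L^2(\Omega)$ show that the difference at $x_j$ tends to zero. This proves (24).

**Step 2. Transport.** Let $\pi'$ and $\pi$ be the densities on $L^2(\Lambda)$ of
$$y'=P\phi+t^{-1/2}P\xi,\qquad y=\phi_j+t^{-1/2}P\xi.$$
Differentiating the Gaussian convolutions gives
$$\nabla\log(\pi'/\pi)(y')=t\big(\mathbb E[P\phi\mid Ph]-a_\tau(Ph)\big).$$

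By [BD1, Theorem 1.1(i)], a bound on $\chi_\mu$ implies a logarithmic Sobolev inequality for $\nu_{\mu,0}$, for the gradient of $L^2(\Lambda)$ and uniformly in $\varepsilon$ and $L$. Gaussian convolution preserves this inequality, with a constant uniform in $t\ge1$. By the Otto–Villani theorem [OV], the squared Wasserstein distance to $\pi$ is then bounded by a constant times the relative Fisher information. Hence (24) provides couplings with
$$\limsup_{j\to\infty}|\Lambda|^{-1}\,\mathbb E\|y-y'\|_2^2\lesssim\delta(\tau)^2,\qquad\delta(\tau):=\tau e(\tau)+\tau^{-3}.$$

**Step 3. Conclusion.** Let $f$ be smooth and compactly supported. Test $y-y'$ against the lattice translates of $f$ supported in the fundamental domain (all translates if $L<\infty$). Average over these translates, using Young's convolution inequality and the stationarity of both laws. After removing the Gaussian factor from the characteristic functions, we obtain
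$$\limsup_{j\to\infty}\big|\mathbb Ee^{i\phi_j(f)}-\mathbb Ee^{i\phi(f)}\big|\lesssim\|f\|_1\,e^{\|f\|_2^2/(2t)}\,\delta(\tau).$$
The right-hand side vanishes as $\tau\to\infty$. ∎

## 6. Scaling Limit and Critical Temperature

### 6.1. Proof of Theorem 1

By (7), the functions $\tau\mapsto1/\chi_\tau$ are nondecreasing and $1$-Lipschitz. By (15), they lie between $\tau/2$ and $2\tau$ for $\tau\ge\tau_0$. Take an arbitrary approximating sequence and a sequence of lattice $\Phi^4$ models. After passing to subsequences, the corresponding functions converge locally uniformly, to $v$ and $v'$ respectively.

Suppose that $v(\mu)>0$ and $v'(\mu)>0$. By Theorem 3, a subsequence of the first sequence converges to a solution of the robust formulation. By Theorem 4, the second sequence converges to the same law. The last assertion of Theorem 3, applied to both, gives $v(\mu)=v'(\mu)$.

Thus $v$ and $v'$ agree wherever both are positive, which includes all large $\mu$. Being continuous, nonnegative and nondecreasing, they agree everywhere. So the limit does not depend on the sequence or the subsequence, and we set $\bar\chi_L=1/v$. Where it is finite, Theorems 3 and 4 show that all limit points of $\nu_{\mu_j,0}$ coincide. ∎

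### 6.2. Proof of the Theorem in the Introduction

By (26) below, $z\to1$ uniformly in $L$. So the stated form of $\beta$ corresponds to $\mu_j\to\mu$.

**Step 1. The torus.** For fixed $L$ and any $\mu$, the lattice $\Phi^4$ susceptibility is bounded as $\varepsilon\to0$; see [BD1, Section 1] and [GH]. Hence $\bar\chi_L(\mu)<\infty$, and Theorem 1 gives item 1.

**Step 2. Infinite volume.** We use the following consequences of the sharpness of the Ising transition and of Simon's inequality [ABF, DT]. Fix $\gamma$ and let $L\to\infty$.

- If $\beta<\beta_c(\gamma)$, the torus susceptibilities stay bounded and the torus measures converge to the unique Gibbs state.
- If $\beta>\beta_c(\gamma)$, the torus susceptibilities are unbounded.

Also, the torus value of $z$ converges to $z_\gamma$, since $g_\gamma$ is summable.

Let $\mu>\mu'>\mu_c$. By Theorem 1, $\chi_{\mu'}$ is bounded for all small $\gamma$ and all large $L$. Letting $L\to\infty$ gives $\beta_c(\gamma)\ge z_\gamma(1-\mu'\gamma^6)$. In particular, $\beta<\beta_c(\gamma)$ for small $\gamma$.

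Given a test function $f$, choose $L(\gamma)\to\infty$ so fast that passing to the torus changes $z$ by $o(\gamma^6)$ and $\mathbb Ee^{iX_\gamma(f)}$ by $o(1)$. Theorem 1 now gives item 2.

**Step 3. A differential inequality.** Let $J_\gamma$ be reflection positive, and let $L/\varepsilon$ be even. The infrared bound [FILS, Bi] states that $\hat S_\tau(p)\le((1-\tau/\Theta)\hat A(p))^{-1}$ for $p\ne0$. Also $\hat S_\tau\le\chi_\tau$. For $-\Theta/2\le\tau\le\tau_0$ and small $\gamma$, we have $\chi_\tau\ge1/(2\tau_0)$, and these bounds give $\hat S_\tau\le3\hat C_{1/\chi_\tau}$. By (8),
$$\mathcal B_\tau\lesssim\chi_\tau^{1/2}+L^{-3}\chi_\tau^2. \tag{25}$$

The Aizenman–Graham inequality [AG] bounds the connected four-point function of (1) by
$$|u_4(x_1,x_2,x_3,x_4)|\le\beta\sum_{y,y'}J_\gamma(y-y')\langle\sigma_{x_1}\sigma_{x_2};\sigma_{y'}\sigma_y\rangle\langle\sigma_y\sigma_{x_3}\rangle\langle\sigma_y\sigma_{x_4}\rangle+\langle\sigma_{x_1}\sigma_{x_2}\rangle\sum_{i=1}^2\langle\sigma_{x_i}\sigma_{x_3}\rangle\langle\sigma_{x_i}\sigma_{x_4}\rangle.$$
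In lattice units, the susceptibility is $\chi^\circ=\Theta\chi_\tau/z$ and the bubble is $\mathcal B^\circ=\mathcal B_\tau/z^2$. Summing the inequality, we obtain
$$\partial_\beta\chi^\circ=(\chi^\circ)^2-\tfrac12\sum_{x_2,x_3,x_4}J_\gamma(x_3-x_4)|u_4|\ge(\chi^\circ)^2-\mathcal B^\circ\big(\beta\,\partial_\beta\chi^\circ+\chi^\circ\big).$$
In our variables, this reads
$$-\partial_\tau\chi_\tau\ge\frac{\chi_\tau^2-(z\Theta)^{-1}\chi_\tau\mathcal B_\tau}{1+\beta z^{-2}\mathcal B_\tau}.$$

**Step 4. The upper bound on $\beta_c$.** Let $\mu<\tau_0$, and suppose that $z_\gamma(1-\mu\gamma^6)<\beta_c(\gamma)$ along a sequence $\gamma\to0$. For each such $\gamma$, the susceptibility $\chi_\mu$ is bounded as $L\to\infty$. So we may choose $L$ large enough that $L^{-3}\chi_\mu^2\le1$.

Then (25) and Step 3 give $-\partial_\tau\chi_\tau\gtrsim\chi_\tau^{3/2}$ on $[\mu,\tau_0]$, with a constant independent of $\mu$ and of small $\gamma$. Integrating and applying Theorem 1, we find
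$$\bar\chi_\infty(\tau)\lesssim(\tau-\mu)^{-2}\qquad\text{for }\mu<\tau\le\tau_0.$$
In particular, $\mu\ge\mu_c$.

Since $\bar\chi_\infty(\tau_0)\ge1/(2\tau_0)$, the same bound shows that $\mu$ cannot be arbitrarily negative. By Step 2, applied to (2), $\mu_c$ is therefore finite; and $\mu_c\le\tau_0$ by (15). We have shown that $\beta_c(\gamma)\le z_\gamma(1-\mu\gamma^6)$ for every $\mu<\mu_c$ and all small $\gamma$. Together with Step 2, this proves item 3. ∎

## Appendix A. Estimates on the Expansion

### A.1. Proof of Lemma 1

In the Kac model, $C_\tau=\Theta^{-1}\sum_{m\ge0}((1-\tau/\Theta)J)^m$. In both models, $C_\tau$ is therefore nonnegative, with mass $1/\tau$ and second moment $\lesssim\tau^{-2}$. The second moment of $J$ is $\lesssim1/\Theta$. This gives the bounds on $\|J\|_{(\tau)}$ and $\|C_\tau\|_{(\tau)}$.

We have $G_\tau=C_\tau-\Theta^{-1}=(1-\tau/\Theta)JC_\tau$. Assumption 1 gives $\hat A\gtrsim|p|^2\hat J$. Hence
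$$0\le\hat G_\tau\lesssim(|p|^2+\tau)^{-1},\qquad0\le\hat K_\tau\le2\hat G_\tau^2+2\Theta^{-2}\hat J.$$
In the Kac model, periodisation increases $J_\gamma(0)$ by $O(\gamma^6)$, by the second moment bound. Thus $L^{-3}\sum_p\hat J(p)\lesssim\Theta^{3/2}$. Summing the bound on $\hat K_\tau$ gives (8).

For (9), the term $\Theta^{-1}$ of $C_\tau$ contributes at most $2w_s(y)/s$. It remains to show that
$$\|G_\tau(\cdot+y)-G_\tau\|_{(\tau)}\lesssim\tau^{-1}v^{1/4},\qquad v:=\sqrt\tau|y|.$$
For $v\ge1$, this is the triangle inequality. For $0<v<1$, Plancherel's identity gives $\|G_\tau(\cdot+y)-G_\tau\|_2\lesssim|y|^{1/2}$. Use Cauchy–Schwarz in the ball of radius $R\tau^{-1/2}$, and the second moment outside it. This yields the bound $\tau^{-1}(R^{7/4}v^{1/2}+R^{-7/4})$, and we choose $R=v^{-1/7}$.

Finally, $\hat A\to|p|^2$ and $\hat J\to1$ locally uniformly. This gives the weak convergence of $C_\tau$. With the above bound on $\hat K_\tau$, it also gives the convergence of $K_\tau$. The functions $J^{1/2}C_\tau$ and $JC_\tau$ converge weakly in $L^2$, and their squared norms are at most $K_\tau(0)\to\|\mathsf C_\tau\|_2^2$. So they converge strongly. Since $JC_\tau\ge0$ has mass $1/\tau$, Scheffé's lemma gives its convergence in $L^1$. ∎

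### A.2. Proof of Lemma 2

Write $m^k_\tau$ for the total mass of $F^{k,1}_\tau$. Write $D^{k,n}_\tau$ for the degree-$n$ kernel of the right-hand side of (11).

**Step 1. The counterterms.** We show that $m^1_1=0$ and $m^2_1\to0$, uniformly in $L$. In this step all kernels are periodised.

Let $V^k$ be a potential with gradient $F^k_\Theta$. Let $\zeta$ be a centred Gaussian field with covariance $G_\tau$. The gradients of
$$\mathbb EV^1(\varphi+\zeta)\qquad\text{and}\qquad\mathbb EV^2(\varphi+\zeta)-\tfrac12\operatorname{Var}V^1(\varphi+\zeta)$$
solve (11) for $k=1,2$, with the correct terminal values. They therefore equal $F^1_\tau$ and $F^2_\tau$.

At $\tau=1$, the potential $V^1$ is Wick ordered with respect to $\zeta$, up to a constant. Writing $F^2_\Theta=\lambda_5\varphi^5+r_2\varphi$, we obtain
$$m^1_1=0,\qquad m^2_1=r_2+15\lambda_5G_1(0)^2-6\lambda^2\int_\Lambda G_1^3.$$
In the $\Phi^4$ model, $m_1^2=0$ by the choice of $r$.

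In the Kac model, $G_1(\varepsilon x)=\Theta g_\gamma(x)$. By (8) and $\|K_s\|_1=s^{-2}$, we have $K_s(0)\lesssim s^{-1/2}$ and $\|K_s\|_3\lesssim s^{-1}$ for $s\ge1$. Integrating in $s$ gives
$$g_\gamma(0)\lesssim\gamma^3,\qquad\Sigma:=\sum_xg_\gamma(x)^3\lesssim\gamma^6|\log\gamma|^3. \tag{26}$$
Inserting (10) and $z=1+g_\gamma(0)-\frac23\Sigma$, we find
$$m^2_1=\Theta\Big[(z^2-1)g_\gamma(0)-2z^3g_\gamma(0)^2+\tfrac23(1-z^4)\Sigma\Big]=O(\gamma^3|\log\gamma|^3).$$

**Step 2. The bounds.** We prove (12) by induction, upwards in $k$ and downwards in $n$, together with
$$\|F^{k,n}_\tau\|_{(\tau)}\lesssim\tau^{1-k\kappa-(n-1)/4}\qquad\text{for }n\ge3. \tag{27}$$
The loop term of (11) is controlled by (8) and by (27) in degree $n+2$. The other terms factorise as $(F^{i,n_1}C_\tau)J(C_\tau F^{l,n_2})$, with $i+l=k$ and $n_1+n_2=n+1$. So the induction hypothesis gives
$$\|D^{k,n}_s\|_{(s)}\lesssim s^{-k\kappa-(n-1)/4}. \tag{28}$$

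Let $n\ge3$. For $k=1$, the kernel is $\lambda\delta_0$, and (27) holds because $\kappa\le1/2$. For $k\ge2$, the bound (28) is integrable at infinity. The terminal kernel vanishes unless $n=2k+1$, in which case it is $O(\Theta^{1-k})$. Integrating from $\Theta$ proves (27), and hence (12).

Let $n=1$. We claim that $|m^k_\tau|\lesssim\tau^{1-k\kappa}$. For $k\le2$, we have $k\kappa<1$, and we integrate (28) from $1$ using Step 1. For $k\ge3$, we have $k\kappa>1$ and $m^k_\Theta=0$, and we integrate from $\Theta$.

Since the terminal kernel is a multiple of $\delta_0$,
$$C_\tau F^{k,1}_\tau=m^k_\tau C_\tau-\int_\tau^\Theta ds\int D^{k,1}_s(dy)\big(C_\tau(\cdot-y)-C_\tau\big). \tag{29}$$
For $k=1$, the integral vanishes, because $D^{1,1}_s$ is a multiple of $\delta_0$. For $k\ge2$, (9) and (28) bound its norm by
$$\tau^{-7/8}\int_\tau^\infty s^{-k\kappa-1/8}\,ds\lesssim\tau^{-k\kappa},$$
since $2\kappa+\frac18>1$. Convolutions commute, so this proves (12).

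**Step 3. Convergence.** We repeat the induction. The weights ensure tightness of the kernels. Weak convergence is therefore preserved under composition, and under contraction with the uniformly bounded, locally uniformly convergent functions $K_s$.

The terminal data enter only through three kinds of quantities:

- the cubic coefficient, for which $\lambda\to\frac13$;
- the coefficients of degree at least five, which tend to zero;
- the masses $m^1_1=0$ and $m^2_1\to0$.

The bounds of Step 2 justify dominated convergence in all integrals over $s$, including (29). The limits are thus determined by a recursion involving only $\mathsf C_s$ and $L$. ∎
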